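\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{\mathbf m}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\begin{document}

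\title{Order ideals and a vector bundle of rank three on $\PP^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic $3$. We construct a stable, and hence
indecomposable, vector bundle of rank $3$ on $\PP^6_k$. It is an explicit
subsheaf of the trivial bundle, defined by a family of lattices over a quadric
cone together with the Frobenius map.

It follows that every regular local ring of dimension $7$ and characteristic $3$
has a module of rank $4$, free on the punctured spectrum, that contains an
element whose order ideal has height $7$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\m)$ be a regular local ring of dimension $d$. By a \emph{vector bundle}
over $R$ we mean a finitely generated reflexive module that is free at every
prime other than $\m$. The \emph{order ideal} of an element $x$ of a module $N$
is $N^*(x)=\{\lambda(x)\mid \lambda\in N^*\}$, where
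$N^*=\operatorname{Hom}_R(N,R)$.

Eisenbud and Evans [1976] and Bruns [1981] extended Krull's height theorem by
proving that $\hgt N^*(x)\le\rank N$ for $x\in\m N$. Eisenbud, Huneke and Ulrich
[2004] studied the minimal generators that violate this bound. For a vector
bundle the most extreme violation, $\hgt N^*(x)=d$, has a geometric meaning: $x$
is a nowhere vanishing section that does not split off, and $N/Rx$ is a nonfree
module of smaller rank that is still free on the punctured spectrum. The size of
such a violation is therefore limited by the answer to an older question, which
goes back to the work of Horrocks [1964] and Hartshorne [1974, 1979]:

\begin{quote}
\emph{How small can the rank of a nonfree vector bundle be, compared with the
dimension of $R$?}
\end{quote}

In the graded case one is asking for bundles of small rank on $\PP^n$, with
$n=d-1$, that are not sums of line bundles. The opening example of Eisenbud,
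Huneke and Ulrich is the bundle $\Omega^1_{\PP^n}(2)$, which has a nowhere
vanishing section when $n$ is odd. The quotient has rank $n-1$, and Tango [1976a]
found indecomposable bundles of rank $n-1$ for all $n\ge3$. Below this rank there
are very few examples. In rank $2$ there are the bundle of Horrocks and Mumford
[1973] on $\PP^4$, the bundle of Tango [1976b] on $\PP^5$ in characteristic $2$,
and the bundles of Mohan Kumar [1997] on $\PP^4$ in positive characteristic.
Horrocks [1978] found bundles of rank $3$ on $\PP^5$, and Mohan Kumar, Peterson
and Rao [2002] gave further examples on $\PP^4$ and $\PP^5$. The introduction of
Ran and Rathmann [2025] contains a recent account. We know of no published
example, in any characteristic, of a nonsplit bundle of rank at most $n-2$ on
$\PP^n$ with $n\ge 6$. Our main result, Theorem 4.3, gives one of rank $n-3$ for
$n=6$:

\begin{mainthm}
Let $k$ be a field of characteristic $3$. There is a stable vector bundle of rank
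$3$ on $\PP^6_k$. In particular, there is an indecomposable one.
\end{mainthm}

The construction uses the characteristic in an essential way. It gives no
information in characteristic $0$, and it does not decide Hartshorne's conjecture
on bundles of rank $2$.

We obtain the bundle by modifying a trivial bundle along a hypersurface $Y$. In
Section 1 we show that in positive characteristic it is enough to have a family of
lattices in $k[s]^r$ parametrized by the reduced hypersurface. This combines two
known ideas. Mohan Kumar [1997] builds bundles on $\PP^n$ out of bundles with a
nilpotent endomorphism on a hyperplane. The Frobenius map spreads data on a
divisor over a thickening of that divisor, as in Ran and Rathmann [2025], and this
lets us replace the hyperplane by another hypersurface.

The new ingredient is the family itself, which lives on the six-dimensional
quadric cone
\[
Y=\{w^2=v_1y_2-v_2y_1\}\subset\Aff^7=\Spec k[v_1,v_2,y_1,y_2,z_1,z_2,w].
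\]
In Section 2 we write down a lattice in $k[s]^3$ depending on four parameters and
compute how a unipotent group moves it. In characteristic $3$ the resulting
formula can be matched with the action of $\SL_2$ on $Y$, and this gives a family
over the open set where $(v_1,v_2)\neq0$. In Section 3 we show that three of its
Pl\"ucker coordinates are, up to sign, $v_1^{30}$, $y_1^{18}$ and $z_1^6$. It
follows that the family extends to every point of $Y$ except the origin.

Section 4 contains the definition of the bundle and the proof of stability. In
the last section we return to order ideals and prove (Corollary 5.2):

\begin{maincor}
Every regular local ring of dimension $7$ and characteristic $3$ has an
indecomposable vector bundle of rank $3$, and a vector bundle $M$ of rank $4$ with
an element $x$ such that $\hgt M^*(x)=7$.
\end{maincor}

We also obtain a nonfree vector bundle of rank $3$ over a ramified regular local
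ring of dimension $7$ and mixed characteristic (Example 5.3). All the computations
are done by hand and appear in the text.

\section{Families of Lattices}

In this section we explain how a family of lattices gives rise to a locally free
sheaf. Throughout the paper $s$ denotes an indeterminate.

\begin{definition}
A \emph{family of lattices} of rank $r$ and level $n$ over a Noetherian scheme
$Y$ is a quasicoherent $\cO_Y[s]$-submodule $\cL\subset\cO_Y[s]^r$ that contains
$s^n\cO_Y[s]^r$ and whose quotient $\cQ=\cO_Y[s]^r/\cL$ is locally free as an
$\cO_Y$-module.
\end{definition}

\begin{proposition}
Let $\cL$ and $\cQ$ be as in Definition 1.1. Let $U$ be a regular integral
Noetherian scheme, let $f$ be a nonzero regular function on $U$, and let
$Z\subset U$ be the subscheme defined by $f^q$ for some $q>n$. Given a morphism
$\pi:Z\to Y$, set
\[
\cQ'=\pi^*\cQ/(s-f)\pi^*\cQ .
\]
Then the natural map $\cO_U^r\to\cQ'$ is surjective, and its kernel is locally
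free of rank $r$. Every associated point of $\cQ'$ has codimension one in $U$.
\end{proposition}

\begin{proof}
The map is surjective because $\cQ'$ is a quotient of
$\cO_Z[s]^r/(s-f)=\cO_Z^r$. For the other assertions it suffices, by the
Auslander--Buchsbaum formula, to show that $\cQ'_x$ has projective dimension at
most one over $\cO_{U,x}$ for every $x\in Z$.

Choose a basis of $\cQ$ at $\pi(x)$. Multiplication by $s$ is given by a square
matrix $\sigma$ with $\sigma^n=0$. Lift $\pi^*\sigma$ to a matrix $\tau$ over
$\cO_{U,x}$, so that $\tau^n\equiv0$ modulo $f^q$. If $K$ is the cokernel of
$f\cdot 1-\tau$, then $\cQ'_x=K/f^qK$. The matrix $\tau$ acts on $K$ as
multiplication by $f$, and hence
\[
f^nK=\tau^nK\subset f^qK .
\]
Since $q>n$, Nakayama's lemma gives $f^nK=0$. Thus $\cQ'_x=K$. The square matrix
$f\cdot1-\tau$ has torsion cokernel, so it is injective and is a free resolution
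of $K$ of length one.
\end{proof}

\begin{remark}[The Frobenius map supplies $\pi$]
Let $R$ be a polynomial ring over a field $k$ of characteristic $p$, let $U$ be
the complement of the origin in $\Spec R$, and let $f\neq0$ be a polynomial with
coefficients in $\mathbf F_p$ and no constant term. Suppose that $\cL$ is a family
of lattices of level $n$ over $V(f)\cap U$. For a power $q>n$ of $p$ let
\[
\theta:R[s]\longrightarrow R
\]
be the $k$-algebra map that raises each variable of $R$ to the $q$th power and
sends $s$ to $f$. Since $\theta(f)=f^q$, it induces a morphism
$\pi:V(f^q)\cap U\to V(f)\cap U$. Proposition 1.2 then yields a locally free
subsheaf $\cN\subset\cO_U^r$.

This sheaf is easy to describe on a chart. Let $x$ be one of the variables, and
let $\Phi$ be a matrix over $R[1/x][s]$ whose column span contains
$s^nR[1/x][s]^r$ and reduces modulo $f$ to $\cL$. Where $x\ne0$, the sheaf $\cQ'$
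is then the cokernel of $\theta(\Phi)$, and $\cN$ is spanned by the columns of
$\theta(\Phi)$.
\end{remark}

\section{A Lattice in Characteristic Three}

From now on $k$ is a field of characteristic $3$. Let $X_1,X_2$ be the standard
basis of $k^2$ and let $V=\Sym^2(k^2)$, with basis
\[
e_1=X_1^2,\qquad e_2=X_1X_2,\qquad e_3=-X_2^2 .
\]
We write $\rho_0$ for the representation of $\SL_2$ on $V$. The matrix
$u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ acts by
\[
\rho_0(u_t):\qquad e_1\mapsto e_1,\qquad e_2\mapsto e_2+te_1,\qquad
e_3\mapsto e_3+te_2-t^2e_1 .
\]

\begin{definition}
For elements $A,B,C,D$ of a $k$-algebra $T$, let $\Lambda(A,B,C,D)$ be the
$T[s]$-submodule of $V\otimes T[s]$ generated by
\begin{align*}
p_1&=e_1+As\,e_2+\bigl(Bs+A^2s^2+(D-AC)s^3+C^2s^4\bigr)e_3,\\
p_2&=s^2e_2+(-As^3+Cs^4)e_3,\\
p_3&=s^5e_3 .
\end{align*}
\end{definition}

It is useful to have equations for this module as well. For
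$\xi=\xi_1e_1+\xi_2e_2+\xi_3e_3$ set
\begin{align*}
\psi(\xi)&=\xi_2-As\,\xi_1,\\
\varphi(\xi)&=\xi_3+(As-Cs^2)\xi_2-\bigl(Bs-A^2s^2+(D+AC)s^3+C^2s^4\bigr)\xi_1 .
\end{align*}
The map $\xi\mapsto(\xi_1,\psi(\xi),\varphi(\xi))$ is a unitriangular change of
coordinates. Since $\varphi(p_1)=3A^2s^2-3ACs^3=0$, it takes $p_1,p_2,p_3$ to
$(1,0,0)$, $(0,s^2,0)$, $(0,0,s^5)$. Therefore
\begin{equation}\label{eq:equations}
\Lambda(A,B,C,D)=\{\xi\mid \psi(\xi)\in(s^2),\ \varphi(\xi)\in(s^5)\}.
\end{equation}
In particular this module contains $s^5V\otimes T[s]$, and the quotient of
$V\otimes T[s]$ by it is $T[s]/(s^2)\oplus T[s]/(s^5)$, a free $T$-module of rank
$7$.

The whole construction rests on the following identity.

\begin{lemma}
For every $t\in T$,
\[
\rho_0(u_t)\,\Lambda(A,B,C,D)=
\Lambda\bigl(A+tB,\ B,\ C+t^3B^2,\ D-t(A^3-BC)\bigr).
\]
\end{lemma}

\begin{proof}
Write $A',B,C',D'$ for the parameters on the right, and $\psi',\varphi'$ for the
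corresponding linear forms. Both sides have $T$-free quotients of rank $7$, so it
is enough to show that the left side is contained in the right side. The element
$\rho_0(u_t)p_3$ is divisible by $s^5$. It remains to check \eqref{eq:equations}
for the images of $p_2$ and $p_1$.

The coordinates of $\xi=\rho_0(u_t)p_2$ are
\[
\xi_1=ts^2+t^2As^3+\cdots,\qquad \xi_2=s^2-tAs^3+\cdots,\qquad
\xi_3=-As^3+Cs^4 ,
\]
where the dots stand for multiples of $s^4$. Thus $\psi'(\xi)\in(s^2)$ and
$\varphi'(\xi)\in(s^3)$. The coefficient of $s^3$ in $\varphi'(\xi)$ is
$-A+A'-tB=0$, and that of $s^4$ is
\[
C-C'-tAA'-t^2AB+tA'^2=C-C'+t^3B^2=0 .
\]

Now let $\xi=\rho_0(u_t)p_1$. Put
\[
E=D-AC,\qquad H=tA-t^2B,\qquad F=D'+A'C'=D+AC-tA^3-tBC+t^3B^2A' .
\]
The coordinates of $\xi$ are
\begin{align*}
\xi_1&=1+Hs-t^2A^2s^2-t^2Es^3+\cdots,\\
\xi_2&=A's+tA^2s^2+tEs^3+\cdots,\\
\xi_3&=Bs+A^2s^2+Es^3+C^2s^4 ,
\end{align*}
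so $\psi'(\xi)\in(s^2)$. In
\[
\varphi'(\xi)=\xi_3+(A's-C's^2)\xi_2-(Bs-A'^2s^2+Fs^3+C'^2s^4)\xi_1
\]
the coefficients of $1$ and $s$ vanish. The coefficient of $s^2$ is
\[
A^2+2A'^2-BH=3(A^2+tAB+t^2B^2)=0 .
\]

The coefficient of $s^3$ is
\[
E-A'C'+(tA^2A'+t^2A^2B+A'^2H)-F .
\]
The expression in parentheses equals $2tA^3+3t^2A^2B-t^3B^2A'$, and
$A'C'=AC+tBC+t^3B^2A'$. So this coefficient is
\[
D-2AC+2tA^3-tBC-2t^3B^2A'-F=0 .
\]

Finally, the coefficient of $s^4$ is
\[
C^2-C'^2+(tA'+t^2B)E-HF-tA^2C'-t^2A^2A'^2 .
\]
In characteristic $3$ we have
\begin{align*}
tA'+t^2B&=H, & E-F&=A'(C-t^3B^2)+tA^3,\\
HA'&=tA^2-t^3B^2, & C^2-C'^2&=t^3B^2(C-t^3B^2).
\end{align*}
Substituting these, we find that the coefficient is
\[
tA^2(C-t^3B^2)+tA^3H-tA^2C'-t^2A^2A'^2=-3t^3A^3B-3t^4A^2B^2=0 .\qedhere
\]
\end{proof}

Next we compute three Pl\"ucker coordinates. Let $W=V\otimes k[s]/(s^5)$, a vector
space of dimension $15$. The image of $\Lambda(A,B,C,D)$ in $W\otimes T$ is a free
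direct summand of rank $8$, with basis
\[
s^jp_1\quad(0\le j\le4),\qquad s^jp_2\quad(0\le j\le 2).
\]
Let $\omega(A,B,C,D)\in\bigwedge^8W\otimes T$ be the exterior product of these
elements. For $i=0,1,2$ let $W_i\subset W$ be the subspace of dimension $7$
spanned by
\[
s^je_1\quad(j<i),\qquad s^je_2\quad(j<2),\qquad s^je_3\quad(j<5-i).
\]
The remaining eight vectors $s^je_l$ form a basis of $W/W_i$. We use this basis to
regard the projection as a linear form
\[
\Delta_i:\textstyle\bigwedge^8W\longrightarrow\bigwedge^8(W/W_i)\cong k .
\]

\begin{lemma}
Up to sign, the values of $\Delta_0,\Delta_1,\Delta_2$ on $\omega(A,B,C,D)$ are
$1$, $C^2$ and $D^2$.
\end{lemma}

\begin{proof}
Modulo $W_0$ the matrix of our eight vectors is unitriangular.

Modulo $W_1$ we have $p_1\equiv C^2s^4e_3$. The other seven vectors have a
unitriangular matrix of coefficients with respect to $s^je_1$ $(j\geq1)$ and
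$s^je_2$ $(j\ge2)$. This gives the value of $\Delta_1$.

Modulo $W_2$ we have
\[
p_1\equiv(D-AC)s^3e_3+C^2s^4e_3,\qquad
sp_1-Ap_2\equiv-A^2s^3e_3+(D+AC)s^4e_3 .
\]
The six basis vectors other than $p_1$ and $sp_1$ have a unitriangular matrix of
coefficients with respect to $s^je_1$ and $s^je_2$ $(j\ge2)$. Hence, up to sign,
the value of $\Delta_2$ is $(D-AC)(D+AC)+A^2C^2=D^2$.
\end{proof}

\begin{remark}
Definition 2.1 was suggested by the affine Grassmannian of the ramified unitary
group in three variables, for which see Pappas and Rapoport [2008]. Let a bar
denote the substitution $s\mapsto-s$, and consider the hermitian form
$\xi_1\bar\eta_3-\xi_2\bar\eta_2+\xi_3\bar\eta_1$. The vector $p_1+Cp_2$ is
isotropic, and $\varphi$ is the pairing with this vector. We shall not use this
interpretation.
\end{remark}

\section{A Family over a Quadric Cone}

We now assemble the lattices of Section 2 into a family over a punctured
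hypersurface. Let
\[
R=k[v_1,v_2,y_1,y_2,z_1,z_2,w],\qquad f=w^2-(v_1y_2-v_2y_1),\qquad S=R/(f),
\]
and let $Y=\Spec S$. This is an integral hypersurface of dimension $6$ whose
singular locus has dimension $2$, so it is normal. The group $\SL_2$ acts on $Y$
by fixing $w$ and multiplying the column vectors $v,y,z$. We let it act on $V$,
and hence on $W$ and $\bigwedge^8W$, by the Frobenius twist of $\rho_0$:
\[
\rho\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}
=\rho_0\begin{pmatrix}\alpha^3&\beta^3\\ \gamma^3&\delta^3\end{pmatrix}.
\]

Over $R[1/v_1]$ we set
\[
g_v=\begin{pmatrix}v_1&0\\ v_2&v_1^{-1}\end{pmatrix}
\]
and
\begin{equation}\label{eq:parameters}
A=\Bigl(\frac{wy_1}{v_1}\Bigr)^3+v_1z_2-v_2z_1,\qquad B=w^9,\qquad
C=\Bigl(\frac{y_1}{v_1}\Bigr)^9,\qquad D=-\Bigl(\frac{z_1}{v_1}\Bigr)^3 .
\end{equation}

\begin{theorem}
There is a family of lattices $\cL$ of rank $3$ and level $5$ over
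$Y\setminus\{0\}$ whose restriction to the open set $v_1\ne0$ is
$\rho(g_v)\Lambda(A,B,C,D)$, with $A,B,C,D$ as in \eqref{eq:parameters}.
\end{theorem}

\begin{proof}
We first work on the slice $Y_0\subset Y$ where $(v_1,v_2)=(1,0)$. There
$y_2=w^2$, so $Y_0$ is an affine space with coordinates $y_1,z_1,z_2,w$. The
stabilizer of $(1,0)$ in $\SL_2$ is the group of the matrices $u_t$. It acts on
$Y_0$ by
\[
y_1\mapsto y_1+tw^2,\qquad z_1\mapsto z_1+tz_2,
\]
fixing $z_2$ and $w$. On $Y_0$ the functions \eqref{eq:parameters} are
\[
A=w^3y_1^3+z_2,\qquad B=w^9,\qquad C=y_1^9,\qquad D=-z_1^3,
\]
and $A^3-BC=z_2^3$. Thus $u_t$ changes $(A,B,C,D)$ into
\[
\bigl(A+t^3B,\ B,\ C+t^9B^2,\ D-t^3(A^3-BC)\bigr).
\]
Since $\rho(u_t)=\rho_0(u_{t^3})$, Lemma 2.2 says that $\rho(u_t)$ carries the
lattice at $p\in Y_0$ to the lattice at $u_tp$. Let $\omega_0:Y_0\to\bigwedge^8W$
be the morphism given by $\omega(A,B,C,D)$. Then $\rho(u_t)\omega_0(p)$ and
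$\omega_0(u_tp)$ differ by a unit on $\Aff^1\times Y_0\cong\Aff^5$. Such a unit is
constant, and setting $t=0$ shows that it is $1$.

Let $Y^\circ\subset Y$ be the open set where $v\ne0$. The map
$\SL_2\times Y_0\to Y^\circ$ given by $(g,p)\mapsto gp$ is the pullback of the map
$\SL_2\to\Aff^2\setminus\{0\}$ that sends a matrix to its first column. So it is a
Zariski locally trivial torsor under the group of the $u_t$. By what we have just
shown, the formula
\[
\omega(gp)=\rho(g)\,\omega_0(p)
\]
defines an $\SL_2$-equivariant morphism $\omega:Y^\circ\to\bigwedge^8W$. The
complement of $Y^\circ$ is the set $v_1=v_2=w=0$, which has codimension $2$ in the
normal variety $Y$. Hence $\omega$ extends to a morphism
$\omega:Y\to\bigwedge^8W$, and the extension is again equivariant.

We claim that $\omega$ is nonzero at every point other than the origin. If
$v_1\neq0$ at the point $p=(v,y,z,w)$, then $g_v^{-1}p$ is the point of $Y_0$ with
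coordinates
\[
\bigl(y_1/v_1,\ z_1/v_1,\ v_1z_2-v_2z_1,\ w\bigr).
\]
So on this chart $\omega=\rho(g_v)\,\omega(A,B,C,D)$, with $A,B,C,D$ as in
\eqref{eq:parameters}. A lower triangular matrix sends $e_l$ into the span of
$e_l,\dots,e_3$. Since $i\le2\le5-i$ for $i=0,1,2$, it preserves $W_i$. The
diagonal entries of $\rho(g_v)$ on $V$ are $v_1^6,1,v_1^{-6}$. The basis of
$W/W_i$ contains $5-i$ multiples of $e_1$ and $i$ multiples of $e_3$, so
$\rho(g_v)$ has determinant $v_1^{6(5-2i)}$ on $W/W_i$. Lemma 2.3 now gives
\[
\Delta_0\omega=\pm v_1^{30},\qquad
\Delta_1\omega=\pm v_1^{18}C^2=\pm y_1^{18},\qquad
\Delta_2\omega=\pm v_1^{6}D^2=\pm z_1^{6}.
\]
These identities hold on a dense open set, and therefore on all of $Y$. At a point
$p\ne0$ of $Y$ one of the vectors $v,y,z$ is nonzero, since otherwise $w^2=0$ as
well. After applying $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$
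if necessary, we may assume that the first coordinate of this vector is nonzero.
Thus $\omega(p)\ne0$, as claimed.

We obtain a morphism from $Y\setminus\{0\}$ to the projective space of lines in
$\bigwedge^8W$. It maps a dense open set into the Grassmannian of
$8$-dimensional subspaces of $W$. As $Y$ is reduced, it factors through the
Grassmannian and defines a subbundle $\overline{\cL}\subset W\otimes\cO$. The map
$\overline\cL\to(W\otimes\cO)/\overline\cL$ induced by $s$ vanishes on a dense open
set, so it vanishes. The preimage $\cL$ of $\overline\cL$ in $V\otimes\cO[s]$ is
the required family.
\end{proof}

\section{A Bundle of Rank Three}

We keep the notation of Section 3, and we identify $V\otimes R$ with $R^3$. Let
$\m$ be the ideal generated by the variables of $R$, and let
$U=\Spec R\setminus\{\m\}$. We apply Remark 1.3 to the family of Theorem 3.1, with
$n=5$ and $q=9$. Thus $\theta$ raises the seven variables to the ninth power and
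sends $s$ to $f$. We obtain an exact sequence
\begin{equation}\label{eq:sequence}
0\longrightarrow\cN\longrightarrow\cO_U^3\longrightarrow\cQ'\longrightarrow0
\end{equation}
in which $\cN$ is locally free of rank $3$. Set $N=\Gamma(U,\cN)$. This module is
reflexive, it is free at every prime other than $\m$, and
$f^5R^3\subset N\subset R^3$.

Here is an explicit description of $N$. The vectors $\varepsilon_i=\rho(g_v)e_i$
are
\[
\varepsilon_1=v_1^6e_1-v_1^3v_2^3e_2-v_2^6e_3,\qquad
\varepsilon_2=e_2-(v_2/v_1)^3e_3,\qquad
\varepsilon_3=v_1^{-6}e_3 .
\]
Let $\Phi$ be the $3$ by $3$ matrix over $R[1/v_1][s]$ with columns
\begin{align*}
\Phi_1&=\varepsilon_1+As\,\varepsilon_2+
\bigl(Bs+A^2s^2+(D-AC)s^3+C^2s^4\bigr)\varepsilon_3,\\
\Phi_2&=s^2\varepsilon_2+(-As^3+Cs^4)\varepsilon_3,\\
\Phi_3&=s^5\varepsilon_3 ,
\end{align*}
where $A,B,C,D$ are given by \eqref{eq:parameters}. By Remark 1.3 the columns of
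$\theta(\Phi)$ generate $N[1/v_1]$. By Proposition 1.2 the only associated point
of $\cQ'$ is the prime $(f)$, which does not contain $v_1$. Therefore
\begin{equation}\label{eq:explicit}
N=R^3\ \cap\ \theta(\Phi)\,R[1/v_1]^3 .
\end{equation}

\begin{lemma}
Grade $R$ by
\[
\deg v_i=83,\qquad \deg y_i=133,\qquad\deg z_i=391,\qquad\deg w=108 ,
\]
and give $e_1,e_2,e_3$ degree $0$. Then $f$ is homogeneous of degree $216$, and
$N$ is a graded submodule of $R^3$.
\end{lemma}

\begin{proof}
The first assertion is clear. Give $s$ degree $24$. Since $216=9\cdot24$, the map
$\theta$ multiplies degrees by $9$. The elements $A,B,C,D$ are homogeneous of
degrees $474$, $972$, $450$, $924$, and
$\varepsilon_1,\varepsilon_2,\varepsilon_3$ are homogeneous of degrees $498$, $0$,
$-498$. It follows that $\Phi_1,\Phi_2,\Phi_3$ are homogeneous of degrees $498$,
$48$, $-378$. Now use \eqref{eq:explicit}.
\end{proof}

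\begin{lemma}
With this grading, $N_j=0$ for $j<1080$, and $(N^*)_j=0$ for $j<0$.
\end{lemma}

\begin{proof}
Note that $1080=5\deg f$. The elements $v_1^{27},v_2^{27}$ form a regular sequence
on $S$, so the coefficients of any $S$-linear relation among
\begin{equation}\label{eq:monomials}
v_1^{54},\qquad v_1^{27}v_2^{27},\qquad v_2^{54}
\end{equation}
lie in $(v_1^{27},v_2^{27})S$. As $27\cdot83>1080$, there is no nonzero relation
whose coefficients have degree less than $1080$. We show that the failure of either
assertion would produce one.

Suppose that $\xi\in N$ is nonzero and homogeneous of degree less than $1080$.
Write $\xi=f^i\xi'$ with $\xi'\in R^3\setminus fR^3$; then $i\le4$. Let
$\varphi_v=\varphi\circ\rho(g_v)^{-1}$. This linear form maps the columns of $\Phi$
into $(s^5)$, so $\theta(\varphi_v)$ maps $N$ into $f^5R[1/v_1]$. Hence
$\theta(\varphi_v)(\xi')$ is divisible by $f$. Modulo $s$, the form $\varphi_v$
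picks out the coefficient of $\varepsilon_3$ with respect to the basis
$\varepsilon_1,\varepsilon_2,\varepsilon_3$. It is therefore given by the row
$(-v_2^6,\ v_1^3v_2^3,\ v_1^6)$. Since $S$ is a domain, we get
\[
-v_2^{54}\xi_1'+v_1^{27}v_2^{27}\xi_2'+v_1^{54}\xi_3'=0\quad\text{in }S,
\]
a relation of the excluded kind.

Now suppose that $\lambda\in N^*$ is nonzero and homogeneous of negative degree.
As $f^5R^3\subset N$, we have $f^5\lambda\in(R^3)^*$. For reasons of degree,
$\lambda\notin(R^3)^*$. Thus $\lambda=f^{-i}\lambda'$ with $1\le i\le5$, where
$\lambda'\in(R^3)^*$ is not divisible by $f$ and has degree less than $1080$. Since
$\theta(\Phi_1)\in N[1/v_1]$, the element $\lambda'(\theta(\Phi_1))$ is divisible
by $f$ in $R[1/v_1]$. But
\[
\theta(\Phi_1)\equiv v_1^{54}e_1-v_1^{27}v_2^{27}e_2-v_2^{54}e_3\pmod f ,
\]
so $\lambda'$ also gives an excluded relation among the monomials
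\eqref{eq:monomials}.
\end{proof}

To pass to ordinary projective space, let $R'=k[x_0,\dots,x_6]$ have the standard
grading. Make it a graded $R$-algebra by
\[
(v_1,v_2,y_1,y_2,z_1,z_2,w)\longmapsto
(x_0^{83},x_1^{83},x_2^{133},x_3^{133},x_4^{391},x_5^{391},x_6^{108}).
\]
Let $\cE$ be the sheaf on $\PP^6_k=\operatorname{Proj}R'$ associated to
$N\otimes_RR'$. Recall that a bundle is \emph{stable} if every nonzero subsheaf of
smaller rank has strictly smaller slope $c_1/\rank$.

\begin{theorem}
The sheaf $\cE$ is a stable vector bundle of rank $3$ on $\PP_k^6$. In particular
it is indecomposable.
\end{theorem}

\begin{proof}
The irrelevant ideal is the only prime of $R'$ lying over $\m$. So $N\otimes_RR'$
is free of rank $3$ at all other primes, and $\cE$ is a vector bundle of rank $3$.

The determinant of the inclusion $\cN\subset\cO_U^3$ is a unit where $f\ne0$. It
equals $\det\theta(\Phi)=f^7$ where $v_1\ne0$. These two open sets cover $U$ up to
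codimension $2$, so $\det\cN=f^7\cO_U$. Hence $c_1(\cE)=-7\cdot216=-1512$, and
$\cE$ has slope $-504$.

The $R$-module $R'$ is free, with a homogeneous basis in nonnegative degrees.
Therefore $N\otimes_RR'$ and its dual $N^*\otimes_RR'$ are reflexive, and they are
the modules of twisted global sections of $\cE$ and $\cE^*$. Lemma 4.2 gives
\[
H^0(\cE(j))=0\quad\text{for }j<1080,\qquad H^0(\cE^*(j))=0\quad\text{for }j<0 .
\]

It suffices to test stability on saturated subsheaves $\mathcal F\subset\cE$. If
$\mathcal F$ has rank $1$, then it is reflexive, so $\mathcal F\cong\cO(-j)$ with
$j\ge1080$. Its slope is less than $-504$. If $\mathcal F$ has rank $2$, then
$(\cE/\mathcal F)^*\cong\cO(-j)$ is a subsheaf of $\cE^*$, so $j\ge0$. In this case
$c_1(\mathcal F)=-1512-j$, and the slope of $\mathcal F$ is at most $-756$. Thus
$\cE$ is stable.
\end{proof}

Formula \eqref{eq:explicit} has coefficients in $\mathbf F_3$ and commutes with
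extension of the ground field. So $\cE$ is defined over $\mathbf F_3$, and it stays
stable over every extension field.

\section{Heights of Order Ideals}

To produce an order ideal of large height we need a nonsplit extension of $N^*$ by
$R$. The symmetry used in Section 3 provides one.

\begin{proposition}
$H^1(U,\cN)\ne0$.
\end{proposition}

\begin{proof}
By \eqref{eq:sequence} it is enough to find a section of $\cQ'$ over $U$ that does
not come from $R^3$. Let $\cQ$ be the quotient bundle of the family in Theorem 3.1.
By \eqref{eq:equations}, every lattice $\Lambda(A,B,C,D)$ contains $s^4e_1$ and
$s^4e_2$. Hence the class of $s^4e_3$ is a section of $\cQ$ over $Y_0$ that is
invariant under the matrices $u_t$. As in the proof of Theorem 3.1, it spreads to an
$\SL_2$-invariant section over $Y^\circ$. This section extends over
$Y\setminus\{0\}$, because $\cQ$ is locally free and $Y$ is normal. Where $v_1\ne0$
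it is the class of $s^4\varepsilon_3$.

Pulling back, we obtain a section of $\cQ'$ over $U$. Its image in the graded module
$R[1/v_1]^3/N[1/v_1]$ is the class of
\[
\theta(s^4\varepsilon_3)=f^4v_1^{-54}e_3 .
\]
This class is nonzero, since the form $\theta(\varphi_v)$ from the proof of Lemma
4.2 takes the value $f^4\notin(f^5)$ on this vector. Its degree is
$4\cdot216-54\cdot83<0$, so it is not in the image of $R^3$.
\end{proof}

Recall that the \emph{trace ideal} $\tr(N)$ of a module $N$ is the sum of the order
ideals of its elements.

\begin{corollary}
Let $P$ be a regular local ring of dimension $7$ and characteristic $3$.
\begin{enumerate}
\item There is an indecomposable vector bundle of rank $3$ over $P$. Its trace
ideal has height $7$.
\item There are a vector bundle $M$ of rank $4$ over $P$ and an element $x\in M$
with $\hgt M^*(x)=7$.
\end{enumerate}
\end{corollary}

\begin{proof}
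Take $k=\mathbf F_3$. A regular system of parameters of $P$ defines a flat map
$R\to P$ such that $\m P$ is the maximal ideal. Duals, order ideals and trace ideals
commute with this extension of scalars.

To prove (1), note that $\tr(N)$ is homogeneous and is contained in no prime other
than $\m$. If it were the unit ideal, there would be an integer $j$ with $N_j\ne0$
and $(N^*)_{-j}\ne0$, contrary to Lemma 4.2. So $\tr(N)$ is $\m$-primary, and the
vector bundle $N\otimes_RP$ has no nonzero free summand. A nontrivial decomposition
would have a reflexive summand of rank one, which would be free.

To prove (2), use Proposition 5.1 to choose a nonsplit extension
\[
0\longrightarrow\cO_U\longrightarrow\mathcal M\longrightarrow\cN^*\longrightarrow0 .
\]
Let $M_0=\Gamma(U,\mathcal M)$. This is a finitely generated reflexive module of
rank $4$ that is free on $U$ locally. Let $x\in M_0$ be the image of $1$. The
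extension splits locally on $U$ but not globally, so $M_0^*(x)$ is a proper ideal
contained in no prime other than $\m$. Now take $M=M_0\otimes_RP$.
\end{proof}

Proposition 1.2 requires the Frobenius map only on the subscheme $f^9=0$. For this
reason the local construction is not confined to rings that contain a field.

\begin{example}
Take $k=\mathbf F_3$, let $\widehat R$ be the $\m$-adic completion of $R$, and let
\[
P=\mathbf Z_3[[v_1,v_2,y_1,y_2,z_1,z_2,w]]/(3-f^9).
\]
This is a regular local ring of dimension $7$ and mixed characteristic, and
$P/(f^9)=\widehat R/(f^9)$. Thus Proposition 1.2 applies to the punctured spectra of
both $P$ and $\widehat R$, with the same scheme $Z$, the same morphism $\pi$ and the
same sheaf $\cQ'$. The modules $P^3$ and $\widehat R^3$ have the same image in the
module of sections of this sheaf. By Proposition 5.1 and flat base change, this
image is a proper submodule. Hence the kernel obtained over $P$ is locally free of
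rank $3$ and has nonzero first cohomology. Its module of sections is a nonfree
vector bundle of rank $3$ over $P$.
\end{example}

We do not know whether $\PP^6$ carries an indecomposable bundle of rank $3$ in any
other characteristic, or whether $\PP^7$ carries one in characteristic $3$.

\section*{Bibliography}

\begingroup
\small
\parindent=0pt
\parskip=4pt

W. Bruns [1981], The Eisenbud--Evans generalized principal ideal theorem and
determinantal ideals, \emph{Proc. Amer. Math. Soc.} \textbf{83}, 19--24.

D. Eisenbud and E. G. Evans [1976], A generalized principal ideal theorem,
\emph{Nagoya Math. J.} \textbf{62}, 41--53.

D. Eisenbud, C. Huneke and B. Ulrich [2004], Order ideals and a generalized Krull
height theorem, \emph{Math. Ann.} \textbf{330}, 417--439.

R. Hartshorne [1974], Varieties of small codimension in projective space,
\emph{Bull. Amer. Math. Soc.} \textbf{80}, 1017--1032.

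R. Hartshorne [1979], Algebraic vector bundles on projective spaces: a problem list,
\emph{Topology} \textbf{18}, 117--128.

G. Horrocks [1964], Vector bundles on the punctured spectrum of a local ring,
\emph{Proc. London Math. Soc.} \textbf{14}, 689--713.

G. Horrocks [1978], Examples of rank three vector bundles on five-dimensional
projective space, \emph{J. London Math. Soc.} \textbf{18}, 15--27.

G. Horrocks and D. Mumford [1973], A rank 2 vector bundle on $\PP^4$ with 15,000
symmetries, \emph{Topology} \textbf{12}, 63--81.

N. Mohan Kumar [1997], Construction of rank two vector bundles on $\PP^4$ in positive
characteristic, \emph{Invent. Math.} \textbf{130}, 277--286.

N. Mohan Kumar, C. Peterson and A. P. Rao [2002], Construction of low rank vector
bundles on $\PP^4$ and $\PP^5$, \emph{J. Algebraic Geom.} \textbf{11}, 203--217.

G. Pappas and M. Rapoport [2008], Twisted loop groups and their affine flag
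varieties, \emph{Adv. Math.} \textbf{219}, 118--198.

Z. Ran and J. Rathmann [2025], A family of indecomposable rank-$n$ vector bundles on
$\PP^n\times\PP^n$ in positive characteristics, arXiv:2503.24339.

H. Tango [1976a], An example of indecomposable vector bundle of rank $n-1$ on
$\PP^n$, \emph{J. Math. Kyoto Univ.} \textbf{16}, 137--141.

H. Tango [1976b], On morphisms from projective space $\PP^n$ to the Grassmann variety
$\operatorname{Gr}(n,d)$, \emph{J. Math. Kyoto Univ.} \textbf{16}, 201--207.

\endgroup

\end{document}
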